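\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pt}{\partial_t}
\newcommand{\vph}{\varphi}
\newcommand{\vth}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title{\sc Finite-time degeneration of the Teichm\"uller harmonic map flow: energy identity and existence}
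\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
When the Teichm\"uller harmonic map flow pinches a collar in finite time, we show that the energy that disappears is exactly that of finitely many branched minimal spheres. This holds for every closed target and along a subsequence of every sequence of times. Each pinching collar carries at least one sphere, and its energy gathers within distance $o(\sqrt{T-t})$ of the central geodesic. We also prove that these singularities occur: for a suitable smooth metric on $T^2\times S^2$, the flow can degenerate in finite time from a closed surface of any genus at least two.
\end{abstract}

\section{Introduction}

The Teichm\"uller harmonic map flow was introduced by Rupflin and Topping \cite{RT1} as a way of breaking an arbitrary map from a surface into branched minimal immersions. Its most delicate possible singularity is the pinching of a collar of the domain in finite time. In this paper we determine what becomes of the energy at such a singularity, and we show that the singularity can form.

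Let $M$ be a closed oriented surface of genus $\gamma\ge2$, let $(N,g_N)$ be a closed Riemannian manifold, and fix $\eta>0$. The flow moves a map $u:M\to N$ and a hyperbolic metric $g$ on $M$ by
\begin{equation}\label{flow}
\pt u=\tau_g(u),\qquad \pt g=\frac{\eta^2}{4}\Rea\big(P_g\Phi(u,g)\big).
\end{equation}
Here $\tau_g(u)$ is the tension field, $\Phi$ is the Hopf differential, and $P_g$ is the $L^2$-projection onto holomorphic quadratic differentials. We write $e=\frac12|du|_g^2$ and $E(t)=\int_Me\,dv_g$, and denote the rate of dissipation by
\[
D(t):=-E'(t)=\|\pt u\|_{L^2}^2+\eta^{-2}\|\pt g\|_{L^2}^2 .
\]
Smooth initial data give a unique smooth solution, which persists until energy concentrates at a point or the injectivity radius tends to zero \cite{R}.

Suppose that $(u,g)$ is smooth on $[0,T)$, $T<\infty$, and \emph{degenerates} at $T$, meaning that $\inj_{g(t)}(M)\to0$. Rupflin and Topping \cite[Theorem 1.1, Propositions 1.3 and 3.3]{RT4} give the following description. Exactly $k\geq1$ simple closed geodesics $\sigma_j(t)$ shrink, with lengths $\ell_j(t)=o(T-t)$. Off a closed set, $g(t)$ converges smoothly locally to a complete hyperbolic metric $h$ on a union of closed Riemann surfaces $M_i$ with punctures. The function $\inj_{g(t)}$ converges uniformly to $\inj_h$, extended by zero. Away from a further finite set $S$, the maps converge to $u_i\in H^1(M_i,N)$. For $x\in S$ the limit
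\begin{equation}\label{Ex}
\E_x:=\lim_{t\uparrow T}E\big(u(t);B_{g(t)}(x,\nu\sqrt{T-t})\big)
\end{equation}
exists and is independent of $\nu>0$, and
\[
E_{thick}:=\lim_{\de\downarrow0}\lim_{t\uparrow T}E\big(u(t);\{\inj_h\ge\de\}\big)=\sum_iE(u_i)+\sum_{x\in S}\E_x .
\]
The rest of $E(T):=\lim_{t\uparrow T}E(t)$ is the energy $E_{thin}:=E(T)-E_{thick}$ lost in the collars.

\subsection{The energy identity at a collar degeneration}

The main result on this loss is \cite[Theorem 1.4]{RT4}. It places $E_{thin}$ on the part of $M$ where $\inj_{g(t)}\le T-t$. Along a sequence with $(T-t_n)D(t_n)\to0$, it splits the maps on that part into bubbles and long connecting cylinders that are mapped near curves. It does not say that these cylinders are free of energy. For general almost harmonic maps they need not be, since they may run slowly along a very long geodesic. At infinite time this is excluded in \cite{HRT} because the Hopf differential tends to zero, which it need not do at a finite time.

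We prove that no energy is lost on the cylinders, and we remove the restriction on the times. By a \emph{bubble} along $t_n\uparrow T$ we mean a nonconstant harmonic map $\omega:S^2\to N$, with centres $x_n$ and scales $r_n\to0$, $r_n\le\inj_{g(t_n)}(x_n)$, having two properties. First, $(M,r_n^{-2}g(t_n),x_n)$ converges to a flat plane or cylinder, which we view as a punctured sphere. Second, in this limit $u(t_n)\to\omega$ weakly in $H^1_{loc}$, and strongly away from finitely many points. Two bubbles are \emph{distinct} if $r_n/r_n'+r_n'/r_n+\dist(x_n,x_n')/r_n\to\infty$.

\begin{thm}\label{main}
Let $(u,g)$ be a smooth solution of \eqref{flow} into a closed target that degenerates at $T<\infty$. There are positive numbers $\E_1,\dots,\E_k$ with sum $E_{thin}$ such that the following hold.
\begin{enumerate}
\item For every $\nu>0$,
\[
\lim_{t\uparrow T}E\Big(u(t);\big\{\dist_{g(t)}(\cdot,\sigma_j(t))\le\nu\sqrt{T-t}\big\}\Big)=\E_j .
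\]
\item Every sequence $t_n\uparrow T$ has a subsequence with finitely many distinct bubbles $\omega_1,\dots,\omega_m$, each centred within distance $o(\sqrt{T-t_n})$ of some $\sigma_j(t_n)$ or of some $x\in S$. Those at $\sigma_j$ have total energy $\E_j$, and those at $x$ have total energy $\E_x$. In particular
\[
\lim_{t\uparrow T}E(t)=\sum_iE(u_i)+\sum_{l=1}^mE(\omega_l).
\]
\item The collars do not reopen: $\sup_{t'\in[t,T)}\ell_j(t')/\ell_j(t)\to1$ as $t\uparrow T$.
\end{enumerate}
\end{thm}

The new content concerns the collars. For the harmonic map flow, bubbling at a point along arbitrary times was proved by Jendrej, Lawrie and Schlag \cite{JLS} for the target $S^2$; see also \cite{SW}, and the introduction of \cite{RWW} for general targets. We include a proof for point concentrations because we need it for moving metrics inside the collars, and because the same argument handles the cylinders.

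Since each $\E_j$ is positive, every pinching collar contains a bubble. This gives the following consequence.

\begin{cor}
Let $E_*\in(0,\infty]$ be the infimum of the energies of nonconstant harmonic spheres in $N$. At a finite-time degeneration, $(k+\#S)E_*\le E(T)$. Smooth initial data with energy less than $E_*$ give a global smooth solution.
\end{cor}

The case $E_*=\infty$ is the main theorem of \cite{RT2}.

\subsection{Finite-time degeneration occurs}

Whether a collar can pinch in finite time was asked in \cite{RT2}. Robertson and Rupflin \cite{RR} proved that it must do so if its image is stretched to length $\ell^{-1/4-\de}$, where $\ell$ is the length of the central geodesic. They obtained examples for the flow from a cylinder into a noncompact target. They also treated a compact target for a rescaled flow, in which the map is harmonic at every time. To our knowledge there has been no example for \eqref{flow} with closed domain and closed target, which is the setting of \cite{RT4} and of Theorem \ref{main}.

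\begin{thm}\label{example}
There is a smooth metric on $N=T^2\times S^2$ with the following property. For every $\gamma\ge2$ and $\eta>0$ there is a smooth solution of \eqref{flow}, from the closed surface of genus $\gamma$ into $N$, that degenerates in finite time.
\end{thm}

The target is a variant of Topping's winding example \cite{T}; related targets appear in \cite{RR,KRT}. As in \cite{RR}, a bubble in the collar drags the image along. In our target the bubble is only driven a distance that is a power of $\log(1/\ell)$, far below the threshold in \cite{RR}, so a different argument is needed. We do not decide whether degeneration is possible for real analytic targets. Nor do we answer the question in \cite{RR} of whether it forces the image of the collar to become arbitrarily long.

In Section \ref{s:metric} we study the metric on a collar and prove part 3 of Theorem \ref{main}. Parts 1 and 2 are proved in Section \ref{s:map}. Theorem \ref{example} is proved in Section \ref{s:example}, which uses only Sections \ref{s:area} and \ref{s:local}.

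\section{Analysis of the metric on a collar}\label{s:metric}

Let $E_0\geq E(0)$. Unless stated otherwise, positive constants $C,c$ depend only on $\gamma,N,\eta$ and $E_0$. We follow the simple closed geodesic $\sigma(t)$ in a fixed homotopy class while its length $\ell(t)$ is below a small constant $\bar\ell$ with the same dependence, and we set
\[
\la:=\log(1/\ell).
\]

\subsection{An area coordinate}\label{s:area}

The collar around $\sigma$ is $(-X,X)\times S^1$ with the metric $\rho^2(ds^2+d\theta^2)$, where
\[
\rho(s)=\frac{\ell}{2\pi\cos(\ell s/2\pi)},\qquad X=\frac{2\pi}{\ell}\Big(\frac\pi2-\arctan\sinh\frac\ell2\Big).
\]
The injectivity radius is comparable to $\rho$. Moreover $1/\rho$ is $1$-Lipschitz in $s$, and $1/\pi\le\rho(X)\le1/2$. With $d_\sigma$ the signed distance to $\sigma$, define $a:=\frac{\ell}{2\pi}\sinh d_\sigma$. Then
\begin{equation}\label{area}
\rho^2=a^2+(\ell/2\pi)^2,\quad da=\rho^2ds,\quad dv_g=da\,d\theta,\quad|\nabla a|=\rho,\quad\Delta a=2a .
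\end{equation}
Since $\pt g$ is trace free, $dv_g$ is independent of time. The next lemma shows that $a$, as a function on $M$, is almost independent of time too.

\begin{lemma}\label{l:a}
On the collar we can write $\pt g=\Rea\big(b\,(ds+i\,d\theta)^2\big)+\Rea\Psi^\perp$, with $b=b(t)\in\mathbb C$, so that
\[
\Rea b=-\frac{\ell\ell'}{2\pi^2},\qquad|b|\le C\ell^{3/2}\sqrt D,\qquad
|\Psi^\perp|+|\nabla\Psi^\perp|+|\pt a|\le C\rho^4\sqrt D\quad\text{where }\rho\le\tfrac16 .
\]
In particular $|\ell'|\le C\sqrt{\ell D}$.
\end{lemma}

\begin{proof}
We have $\pt g=\Rea\Psi$ with $\Psi=\sum_nb_ne^{n(s+i\theta)}(ds+i\,d\theta)^2$ and $\|\Psi\|_{L^2}\le C\sqrt D$. Let $b=b_0$ and let $\Psi^\perp$ be the sum of the other modes. The modes are orthogonal on each circle, and $\int\rho^{-2}ds\ge c\ell^{-3}$, which bounds $b$. Integrating over the two end pieces of unit length gives $|b_n|\le Ce^{-|n|(X-1)}\sqrt D$. Since $X-|s|\ge1/\rho-\pi$, the bounds on $\Psi^\perp$ follow. The formula for $\Rea b$ is the first variation of length along $\sigma$.

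The first variations of $\ell$ and $d_\sigma$ are linear in $\pt g$, so we treat the two parts separately. The first part is invariant under rotations and under $(s,\theta)\mapsto(-s,-\theta)$, so it gives $\sigma$ no normal velocity. Its contribution to $\pt d_\sigma$ is therefore
\[
\frac12\Rea b\int_0^{d_\sigma}\Big(\frac{\ell}{2\pi}\cosh y\Big)^{-2}dy=-\frac{\ell'}{\ell}\tanh d_\sigma,
\]
and its contribution to $\pt a=\frac{\ell'}{2\pi}\sinh d_\sigma+\rho\,\pt d_\sigma$ is zero.

The second part does not change $\ell$. By the linearised geodesic equation, it gives $\sigma$ a normal velocity $v$ with $|v''-v|\le C|\nabla\Psi^\perp|$, where primes refer to arclength. The maximum principle gives $|v|\le C\ell^4\sqrt D$. Adding the integral of $|\Psi^\perp|$ along the normal geodesic, we find that this part contributes at most $C\rho^4\sqrt D$ to $|\pt d_\sigma|$.
\end{proof}

\subsection{The Hopf differential and local energy estimates}\label{s:local}

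Define
\[
\psi(s)=\int_{S^1}|u_s|^2-|u_\theta|^2\,d\theta,\qquad\chi(s)=\int_{S^1}\langle u_s,u_\theta\rangle\,d\theta,\qquad\vth(s)=\int_{S^1}|u_\theta|^2\,d\theta .
\]
The energy over an interval $J$ is $E(J)=\int_J(\frac12\psi+\vth)\,ds$. Let $\tau_0=\rho^2\tau_g(u)$ be the tension for the flat metric. Integration by parts gives
\begin{equation}\label{poho}
\psi'=2\int_{S^1}\langle\tau_0,u_s\rangle,\qquad\chi'=\int_{S^1}\langle\tau_0,u_\theta\rangle,\qquad
\osc_J\psi+\osc_J\chi\le C\big(\sup_J\rho\big)\sqrt{D\,E(J)} .
\end{equation}

We use two known estimates. First, by \cite[Lemma 2.3]{RT2},
\begin{equation}\label{length}
\Big|\la'-\kappa\,\ell\int_{-X}^X\psi\rho^{-2}ds\Big|\le C\ell,\qquad\kappa=\frac{\eta^2}{16\pi^3}.
\end{equation}
In particular $|\ell'|\le C$. Second, there is $\ep_0=\ep_0(N)>0$ with the following property \cite[Lemma 2.3]{RR}. For a map from a finite flat cylinder with total energy $E_{cyl}$, let $\A$ be the set of those $s$ that lie within distance $1$ of an end or have $E([s-1,s+1])\ge\ep_0$. Then
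\begin{equation}\label{angular}
\vth(s)\le CE_{cyl}\,e^{-\dist(s,\A)}+C\iint|\tau_0(q,\theta)|^2e^{-|s-q|}\,dq\,d\theta\qquad\text{if }\dist(s,\A)\ge1 .
\end{equation}
We take $\ep_0$ to be smaller than $E_*$ and than the constant in the usual $\ep$-regularity theorem for maps with tension in $L^2$ \cite{DT}.

On the collar, $\A=\A(t)$ is covered by at most $C$ intervals of length $4$. Call $s$ \emph{far} if $\dist(s,\A)\ge4\la$. The points that are not far form a set of measure at most $C\la$. Estimate \eqref{minus} below is a variant of \cite[Lemma 2.1]{RR}; it will matter that it is linear in $\sqrt D$.

\begin{lemma}\label{l:hopf}
With $\psi^-=\max(-\psi,0)$ and $\I:=\ell\int|\psi|\rho^{-2}ds$, we have
\begin{gather}
|\psi|+|\chi|\le C\rho(1+\sqrt D),\qquad\int_{\rm far}\vth\rho^{-2}ds\le C(1+D),\label{basic}\\
\int(\psi^-+|\chi|)\rho^{-1}ds\le C\la(1+\sqrt D),\label{minus}\\
|\la'-\kappa\I|\le C\la(1+\sqrt D).\label{rate}
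\end{gather}
\end{lemma}

\begin{proof}
Each $s$ lies in an interval of length $c/\rho(s)$ on which $\rho\le2\rho(s)$. The mean of $|\psi|+|\chi|$ over this interval is at most $C\rho(s)$, so \eqref{poho} gives the first estimate. The second follows from \eqref{angular}, because $\rho^{-1}(s)\le\rho^{-1}(q)(1+|s-q|)$ and $\iint|\tau_0|^2\rho^{-2}\le D$.

For \eqref{minus}, use the first estimate at the points that are not far. At far points use $\psi^-+|\chi|\le C\sqrt{\vth(\psi+2\vth)}$, Cauchy--Schwarz and the second estimate. Finally, \eqref{rate} follows from \eqref{length} and \eqref{minus}, since $\ell\le2\pi\rho$.
\end{proof}

For a Lipschitz function $\vph$ on $M\times[0,T)$, the energy $E_\vph=\int\vph\,e\,dv_g$ satisfies
\begin{equation}\label{local}
E_\vph'=\int\Big(e\,\pt\vph-\vph|\pt u|^2-\langle\pt u,du(\nabla\vph)\rangle-\tfrac12\vph\langle\pt g,u^*g_N\rangle\Big)dv_g .
\end{equation}
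If $\vph$ is a function of $a$ and $t$, the part of the last term that involves $b$ is
\begin{equation}\label{bterm}
-\int\vph\big(\tfrac12\psi\Rea b-\chi\Ima b\big)\rho^{-2}ds .
\end{equation}
Although $\pt g$ is unbounded on the collar, this term is integrable in time. That is what allows us to cut off inside the degenerating region.

\begin{lemma}\label{l:local}
Let $\vph=\vph(a)$ be $C^{1,1}$, with values in $[0,1]$ and support in $[-\frac18,\frac18]$. Then
\begin{equation}\label{loc1}
|E_\vph'|\le C\sup(\rho|\vph'|)\sqrt D+C(1+D).
\end{equation}
If also $\rho^2|\vph'|\le1$, then
\begin{equation}\label{virial}
\Big|E_\vph'-\frac12\int\vph''\psi\,da\Big|\le C(1+D).
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas \ref{l:a} and \ref{l:hopf}, the term \eqref{bterm} is at most
\[
C\sqrt{\ell D}\,\big(|\la'|+\la(1+\sqrt D)\big)\le C(1+D).
\]
The term involving $\Psi^\perp$ is at most $C\sqrt D$. The first term in \eqref{local} is at most $C\sup(\rho^4|\vph'|)\sqrt D$, and the second is at most $D$. The third is at most $C\sup(\rho|\vph'|)\sqrt D$. By \eqref{area} and \eqref{poho} it also equals $-\frac12\int\vph'(a)\psi'(s)\,ds=\frac12\int\vph''\psi\,da$.
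\end{proof}

\subsection{Collars do not reopen}

Estimate \eqref{rate} gives
\begin{equation}\label{loglog}
(\log\la)'\ge-C(1+\sqrt D).
\end{equation}
This still allows $\ell$ to grow by a large factor. The loss comes from the short stretches between neighbouring bubbles, where $\psi$ may be negative. We remove it by averaging in time with \eqref{virial}.

\begin{prop}\label{p:mono}
If $\ell\le\bar\ell$ on $[t_1,t_2]$, then
\[
\log\frac{\ell(t_2)}{\ell(t_1)}\le C\int_{t_1}^{t_2}(1+D)\,dt+C\sup_{[t_1,t_2]}\ell^{1/8}.
\]
\end{prop}

Part 3 of Theorem \ref{main} is an immediate consequence.

\begin{proof}
Let $V(t)=\la(t)+C_1\int_{t_1}^t(1+D)$, with $C_1$ large. We claim that whenever $t_0\geq t_1$ and $t_0+\ell(t_0)^{1/2}\le t_2$, there is $t'\in(t_0,t_2]$ with $V(t')\ge V(t_0)$. Granting this, the last time $t^*$ with $V(t^*)\ge V(t_1)$ satisfies $t_2-t^*\le\ell(t^*)^{1/2}$. Then \eqref{loglog} gives $\la(t_2)\ge\la(t^*)-C\la(t^*)\ell(t^*)^{1/4}$, and the proposition follows.

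To prove the claim, write $\ell_0,\la_0$ for the values at $t_0$. If $D(t_0)>\la_0^2$, then $V'\ge0$ near $t_0$ by \eqref{loglog}. So assume that $D(t_0)\le\la_0^2$.

\emph{Step 1: choice of scales.} There are $\La\in[\la_0^2,\la_0^C]$ and at most $C$ points $s_m$, at mutual distance at least $\La^5$, such that $\A(t_0)\subset\bigcup_m[s_m-\La,s_m+\La]$. Indeed, start with $\La=\la_0^2$, and whenever two centres are closer than $\La^5$, discard one and replace $\La$ by $\La^6$. Put $I=[t_0,t_0+\ell_0\La^2]$. We show that $t'=t_0+|I|$ works.

If $\int_ID\ge\la_0^2|I|$, then \eqref{loglog} gives $\la(t')\ge\la_0-C\la_0\int_I(1+\sqrt D)\ge\la_0-C\int_ID$, as required. So assume that $\int_ID\le\la_0^2|I|$. Then
\begin{equation}\label{slow}
\int_I\sqrt D\le\la_0\ell_0\La^2,\qquad\ell/\ell_0=1+O(\ell_0^{1/3})\ \text{ on }I,
\end{equation}
the latter by Lemma \ref{l:a}.

Let $a_m,\rho_m$ be the values of $a,\rho$ at $(s_m,t_0)$. For those $m$ with $\rho_m\le2\la_0\ell_0$, define
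\[
\de_m=\rho_m^2\La^4,\qquad W_m=\{|a-a_m|\le4\de_m\},\qquad W_m'=\{|a-a_m|\le\de_m\}.
\]
The $W_m$ are disjoint and have $s$-length about $8\La^4$. Let $W'=\bigcup W_m'$.

\emph{Step 2: the negative part of $\psi$ outside $W'$.} At time $t_0$, let $J\subset\{\rho\le3\la_0\ell_0\}$ be an interval of length at most $10\La^4$ at distance at least $2\La$ from all the $s_m$. Its points are far, so \eqref{basic} gives
\begin{equation}\label{smallJ}
E(J)\le\ell_0^{1/2}.
\end{equation}

Now let $t\in I$, and take a value of $a$ outside $W'$ at which $\rho\le\la_0\ell_0$. Choose a cut-off $\vph(a)$ that, at time $t_0$, equals $1$ within $s$-distance $\La^4/4$ of this value and vanishes beyond $s$-distance $\La^4/2$. We may arrange that $\rho|\vph'|\le C/(\ell_0\La^4)$ throughout $I$. By \eqref{smallJ}, \eqref{loc1} and \eqref{slow}, we have $E_\vph(t)\le C\la_0\La^{-2}<\ep_0$. Hence the chosen point is far at time $t$.

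Set $w=\ell\rho^{-4}$, so that $w\,da=\ell\rho^{-2}ds$. Where $\rho\le\la_0\ell_0$ we use $\psi^-\le\vth$ and \eqref{basic}, and elsewhere we use \eqref{minus}. This gives
\begin{equation}\label{outside}
\int_{a\notin W'}\psi^-w\,da\le C(1+D)\qquad\text{on }I.
\end{equation}

\emph{Step 3: the contribution of $W'$.} Let $P$ be the even $C^{1,1}$ function with $P(0)=0$ and $P''=1,-1,1,0$ on $(0,1),(1,3),(3,4),(4,\infty)$ respectively. It is supported in $[-4,4]$, and $0\le P(y)\le y^2/2$. Put
\[
w_m=\ell_0\rho_m^{-4},\qquad\vph(a)=\sum_mw_m\de_m^2\,P\Big(\frac{a-a_m}{\de_m}\Big).
\]
Then $\vph+\rho^2|\vph'|\le C\ell_0\La^8\le1$. Within $s$-distance $2\La$ of $s_m$ we have $\vph\le C\ell_0\La^2$, and on the rest of $W_m$ we can use \eqref{smallJ}. Thus $E_\vph(t_0)\le C\ell_0\La^2=C|I|$. Since $E_\vph(t')\ge0$, \eqref{virial} yields
\begin{equation}\label{vir2}
\int_I\int\vph''\psi\,da\,dt\ge-C\int_I(1+D).
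\end{equation}

Let $\tilde w$ equal $w_m$ on each $W_m$ and $w$ elsewhere. On $W_m$ we have $|w-w_m|\le C\ell_0^{1/3}w_m$, so \eqref{basic} gives
\[
\int|\psi||w-\tilde w|\,da\le C\ell_0^{1/3}\La^4(1+\sqrt D)\le C(1+D).
\]
Also $0\le\tilde w-\vph''\le Cw$, and $\tilde w=\vph''$ on $W'$. With \eqref{length} and \eqref{outside} we obtain
\[
\la'\ge\kappa\int\vph''\psi\,da-C(1+D)\qquad\text{on }I.
\]
Integrating and using \eqref{vir2} proves the claim.
\end{proof}

\section{Analysis of the map at a degeneration}\label{s:map}

In this section $(u,g)$ is as in Theorem \ref{main}. We work on one collar at a time and usually omit the index $j$. Fix a smooth even function $\vph_1$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $\vph_\de=\vph_1(a/\de)$.

\subsection{Where the energy is lost}

\begin{prop}\label{p:where}
There are numbers $\E_j\ge\ep_0$ with sum $E_{thin}$ such that, on the $j$th collar,
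\[
E\big(u(t);\{|a|\le\de(t)\}\big)\to\E_j\qquad\text{as }t\uparrow T
\]
whenever $\de(t)\to0$ and $\de(t)\ge\nu\ell_j(t)\sqrt{T-t}$ for some $\nu>0$.
\end{prop}

Since $a=\frac{\ell}{2\pi}\sinh d_\sigma$, this contains part 1 of Theorem \ref{main}.

\begin{proof}
For fixed small $\de$, \eqref{loc1} shows that $\E(\de):=\lim_{t\uparrow T}E_{\vph_\de}(t)$ exists. It is monotone in $\de$, and we let $\E_j=\lim_{\de\downarrow0}\E(\de)$. The injectivity radius converges uniformly and is comparable to $\rho$. So for $t$ near $T$, the complement of $\{\inj_h\ge\de\}$ lies between the unions over all $k$ collars of $\{|a|\le c\de\}$ and of $\{|a|\le C\de\}$. Hence $\sum\E_j=E_{thin}$.

Let $t_0$ be near $T$ and $\de\ge\nu\ell(t_0)\sqrt{T-t_0}$. By Proposition \ref{p:mono}, $\ell\le2\ell(t_0)$ on $[t_0,T)$. On this interval we therefore have $\rho|\vph_\de'|\le C+C\nu^{-1}(T-t_0)^{-1/2}$. Integrating \eqref{loc1} gives
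\[
|E_{\vph_\de}(t_0)-\E(\de)|\le C(1+\nu^{-1})\big(T-t_0+E(t_0)-E(T)\big)^{1/2}.
\]
Taking $\de=\de(t_0)$ and $\de=\de(t_0)/2$ proves the stated convergence.

To show that $\E_j\ge\ep_0$, we localise the weighted energy argument of \cite{RT2}. Suppose that $\E_j<\ep_0$. Fix a small $\de$ such that $\{|a|\le4\de\}$ has energy less than $\ep_0$ for all $t$ near $T$. Constants may now depend on $\de$. Put
\[
w=\vph_\de^2\rho^{-2},\qquad\J=\int we\,dv_g,\qquad Y=\int w|\pt u|^2dv_g,\qquad\Theta=\int w\rho^{-2}\vth\,ds .
\]
On the support of $w$ we have $\dist(s,\A)\ge\max(1,\rho^{-1}-C)$, so \eqref{angular} gives $\Theta\le C(1+D+Y)$.

Apply \eqref{local} with the weight $w$. By Lemma \ref{l:a}, $\pt\rho^{-2}=\rho^{-4}\Rea b+O(\sqrt D)$. The resulting term $\Rea b\int w\rho^{-2}(\frac12\psi+\vth)\,ds$ cancels the $\psi$ term of \eqref{bterm}, leaving $\Theta\Rea b$. The $\chi$ term is at most $C|b|\ell^{-1}\sqrt{\Theta\J}$. Finally, $|\nabla w|\le C(w+\sqrt w)$. Since $|\Rea b|\le C\ell$ and $|b|\le C\ell^{3/2}\sqrt D$, we obtain for $t$ near $T$
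\[
\J'\le-Y+C\sqrt{Y(1+\J)}+C\ell\Theta+C(1+D)(1+\J)\le C(1+D)(1+\J).
\]
Thus $\J$ is bounded. But \eqref{length} gives $|\la'|\le C\ell(1+\J)$, which contradicts $\ell\to0$.
\end{proof}

\subsection{Extracting bubbles at arbitrary times}

Fix any sequence $t_n\uparrow T$; we pass to subsequences without changing notation. We work either in a small fixed disc around some $x\in S$, with $h_n:=T-t_n$, or in one collar, with $h_n:=\ell_n:=\ell(t_n)$. Let $I_n=[t_n-h_n,t_n]$. Then $\int_{I_n}D\to0$. In the collar case, Lemma \ref{l:a} shows that $\ell/\ell_n\to1$ uniformly on $I_n$.

By \cite[Lemma 2.6]{RT3}, $|\pt g|_{C^m}\le C_m\inj^{-1/2}\|\pt g\|_{L^2}$ pointwise for each $m$. In both cases, therefore,
\begin{equation}\label{static}
\int_{I_n}\|\pt g\|_{C^m}\,dt\to0
\end{equation}
on the region in question.

Suppose that $r_n^2\le h_n$, and let $\vph_n$ be uniformly bounded cut-offs in this region with $|\nabla\vph_n|\le C/r_n$ and $\int_{I_n}\sup|\pt\vph_n|\,dt\to0$. Then \eqref{local} and \eqref{static} give
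\begin{equation}\label{transfer}
\sup_{t\in[t_n-r_n^2,\,t_n]}|E_{\vph_n}(t)-E_{\vph_n}(t_n)|\to0 .
\end{equation}
The condition on $\pt\vph_n$ holds for cut-offs that are fixed on $M$ and for rescaled functions of $\dist_{g(t)}(\cdot,y_n)$. By Lemma \ref{l:a}, it also holds for functions of $a$ supported in $\{|a|\le C\ell_n\}$ with $|\vph_n'|\le C\ell_n^{-2}$. We can always choose $t_n'\in[t_n-r_n^2,t_n]$ with $r_n^2D(t_n')\to0$. We call these \emph{good times at scale $r_n$}.

A \emph{frame} is a sequence $(x_n,r_n)$ with $r_n\le\min(\inj_{g(t_n)}(x_n),\sqrt{h_n})$, and with $\dist(x_n,x)=O(\sqrt{h_n})$ or $a(x_n)=O(\ell_n)$ respectively. From now on, bubbles are taken in frames.

\begin{lemma}\label{l:blow}
After passing to a subsequence, the following hold.
\begin{enumerate}
\item In any frame, $u(t_n)$ converges weakly in $H^1_{loc}$ to a harmonic map $\omega$ of finite energy. The energy measures converge to that of $\omega$ plus finitely many atoms, each of mass at least $\ep_0$, and the convergence of the maps is strong away from the atoms. Each atom is the limit of the centres of a bubble of scale $o(r_n)$.
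\item In a collar, let $y_n=O(\ell_n)$ be real numbers, and let $r_n\le\sqrt{\ell_n}$ with $r_n/\ell_n\to\infty$. Push the energy measure of $u(t_n)$ forward to $\R$ by $(a-y_n)/(\ell_nr_n)$. The limit is a finite sum of atoms, each of mass at least $\ep_0$. Each atom is the limit of the images of the centres of a bubble.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At good times $t_n'$ the rescaled tension tends to zero in $L^2$. The convergence statements therefore hold for $u(t_n')$ by the standard theory \cite{DT}, the rescaled metrics having the same limit by \eqref{static}. The rescaled $L^2$ distance between $u(t_n')$ and $u(t_n)$ is at most $C(\int_{I_n}D)^{1/2}\to0$. By \eqref{transfer}, their energy measures have the same limit. So $u(t_n)$ has the same weak limit, and away from the atoms the convergence of the norms makes the convergence strong. The map $\omega$ extends to $S^2$ by the removable singularity theorem.

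Given an atom $p$, take a compact neighbourhood containing no other atom. Let $r_n'$ be the least radius for which some ball centred in this neighbourhood has energy $\ep_0/2$ at time $t_n$. Then $r_n'=o(r_n)$, and the centres converge to $p$. In this new frame there are no atoms and the limit is nonconstant, so it is a bubble.

(2) By \eqref{transfer} we may compute the limit measure at good times. Consider a compact interval of mass less than $\ep_0$. It corresponds to an $s$-interval of length comparable to $r_n/\ell_n$, whose energy is less than $\ep_0$ for large $n$. By \eqref{basic} and \eqref{angular}, the energy of its middle half is at most
\[
Cr_n(1+\sqrt D)+Ce^{-cr_n/\ell_n}+C\ell_n^2D\to0 .
\]
This proves the first assertion.

Near an atom, let $r_n'$ be least such that some $a$-interval of half-length $\ell_nr_n'$ has energy $\ep_0/2$ at time $t_n$. Again $r_n'=o(r_n)$, and the centres converge to the atom. If $r_n'/\ell_n\to\infty$ along a subsequence, the limit at scale $r_n'$ is nonzero but has no atom of mass at least $\ep_0$, contradicting the first assertion. So $r_n'=O(\ell_n)$. The frame of scale $\ell_n/2$ centred there has nonzero limit measure, and part (1) provides the bubble.
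\end{proof}

\subsection{Necks carry no energy}

We treat annuli and cylinders together. Let $r_n^-\le r_n^+$ and $d=d_n(\cdot,t)$ be of one of the following two kinds.
\begin{itemize}
\item[(A)] $d=\dist_{g(t)}(\cdot,y_n)$ and $r_n^+=o(r_n)$, for some frame $(y_n,r_n)$.
\item[(B)] In a collar, $d=\frac{2\pi}{\ell_n}\min_i|a-a_n^i|$ for a fixed finite number of sequences $a_n^i=o(\ell_n)$, with $r_n^-/\ell_n\to\infty$ and $r_n^+=\sqrt{\ell_n}$.
\end{itemize}
In both cases $|\nabla d|\le2$ on $\{d\le Kr_n^+\}$, for fixed $K$ and large $n$.

\begin{lemma}\label{l:neck}
Suppose that for every $K>1$,
\begin{equation}\label{hyp}
\sup_{r\in[r_n^-,r_n^+]}E\big(u(t_n);\{r/K\le d\le Kr\}\big)\to0 .
\end{equation}
Then $E(u(t_n);\{r_n^-\le d\le r_n^+\})\to0$.
\end{lemma}

\begin{proof}
We examine the scale $r$ at the time $t_n-r^2$, as in Struwe's monotonicity formula \cite{S}. For a continuous, compactly supported $\zeta$ on $[0,\infty)$ with $0\le\zeta(y)\le C_\zeta y^2$, define
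\[
G(y)=\int_y^\infty\zeta(y')\frac{dy'}{y'},\qquad H(r)=\int G(d/r)\,e\,dv_g,\qquad Q_n(\zeta)=\int_{r_n^-}^{r_n^+}\Big(\int\zeta(d/r)\,e\,dv_g\Big)\frac{dr}{r}.
\]
The integrals over $M$ are evaluated at time $t_n-r^2$.

Differentiate $H$ using \eqref{local}. The explicit dependence of $G(d/r)$ on $r$ produces the integrand of $Q_n(\zeta)$. Since $|\nabla G(d/r)|\le C_\zeta'\sqrt{\zeta(d/r)}/r$, Cauchy--Schwarz bounds the integral of the flux term by $C_\zeta''(Q_n(\zeta)\int_{I_n}D)^{1/2}$. The other terms, including the one from $\pt d$, have integral $o(1)$ by \eqref{static} and Lemma \ref{l:a}. As $0\le H\le G(0)E_0$, it follows that
\begin{equation}\label{Q}
Q_n(\zeta)=H(r_n^+)-H(r_n^-)+o(1),\qquad\limsup_nQ_n(\zeta)\le E_0\int_0^\infty\zeta(y)\frac{dy}{y}.
\end{equation}
Fix $\zeta_0$ supported in $[1,2]$ with $\int\zeta_0\,dy/y=1$. By \eqref{Q}, \eqref{transfer} and \eqref{hyp}, the energy that we wish to estimate is at most $Q_n(\zeta_0)+o(1)$.

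Fix a large $K$. By \eqref{transfer}, \eqref{hyp} remains true with $t_n$ replaced by $t_n-r^2$. We claim that for large $n$, at time $t_n-r^2$,
\begin{equation}\label{step}
E(\{r\le d\le2r\})\le\frac CK\int\Big(\frac{d^2}{r^2}\mathbf 1_{\{d\le2r\}}+\mathbf 1_{\{r/K\le d\le Kr\}}\Big)e\,dv_g+C_Kr^2D,
\end{equation}
except for a set of $r$ whose measure with respect to $dr/r$ is at most $C\log K$. Here $C$ is independent of $K$.

In case (A) there are no exceptions. In polar coordinates the metric is $\sinh^2d\,(ds^2+d\theta^2)$, with $s=\log\tanh(d/2)$. Define $\psi$ and $\vth$ in these coordinates. The annulus $\{r/K\le d\le Kr\}$ has energy less than $\ep_0$, so \eqref{angular} bounds $\vth$ on $\{r\le d\le2r\}$ by $CK^{-1}E(\{r/K\le d\le Kr\})+CK^2r^2D$. Integrating $\psi'$ from the centre, we get on the same set
\[
|\psi|\le C\Big(D\int_{\{d\le2r\}}d^2e\,dv_g\Big)^{1/2}\le\frac1K\int_{\{d\le2r\}}\frac{d^2}{r^2}e\,dv_g+CKr^2D .
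\]
These two bounds give \eqref{step}.

In case (B), exclude those $r$ for which some $\frac{2\pi}{\ell_n}|a_n^i-a_n^{i'}|$ lies in $[r,4Kr]$. For the remaining $r$, the set $\{r\le d\le Kr\}$ consists of a bounded number of cylinders $J\times S^1$, with $|J|$ comparable to $Kr/\ell_n$. In each, the part $J'$ where $d\le2r$ has length at most $Cr/\ell_n$. Comparing $|\psi|$ with its mean over $J$ by \eqref{poho}, we find
\[
\int_{J'}|\psi|\,ds\le\frac CKE(J)+Cr\sqrt{D\,E(J)}\le\frac CKE(J)+CKr^2D .
\]
Apply \eqref{angular} on the component of $\{r/K\le d\le Kr\}$ containing $J\times S^1$. This gives
\[
\int_{J'}\vth\,ds\le Ce^{-cr/\ell_n}E(\{r/K\le d\le Kr\})+C\ell_n^2D .
\]
Since $r/\ell_n\to\infty$, \eqref{step} follows.

Now choose $\zeta\ge y^2\mathbf 1_{[0,2]}+\mathbf 1_{[1/K,K]}$ with $\int\zeta\,dy/y\le C\log K$, and integrate \eqref{step} with respect to $dr/r$. The last term contributes at most $C_K\int_{I_n}D\to0$. The excluded values of $r$ contribute $o(1)$ to $Q_n(\zeta_0)$, by \eqref{hyp} at time $t_n-r^2$. Hence \eqref{Q} gives $\limsup_nQ_n(\zeta_0)\le CK^{-1}\log K$. Let $K\to\infty$.
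\end{proof}

\subsection{All lost energy is carried by bubbles}

\begin{proof}[Proof of part 2 of Theorem \ref{main}]
Distinct bubbles occupy asymptotically disjoint parts of the energy, and each has energy at least $\ep_0$. After passing to a subsequence, we can therefore choose a finite family of distinct bubbles that cannot be enlarged along any further subsequence. We may assume that all ratios of their scales and mutual distances converge in $[0,\infty]$. By \eqref{Ex} and Proposition \ref{p:where}, their centres are within $o(\sqrt{T-t_n})$ of $x$ or of $\sigma(t_n)$.

\emph{Step 1: atoms.} Let $p$ be an atom in a frame $(x_n,r_n)$. Let $\mathcal B$ consist of the members of the family that have scale $o(r_n)$ and converge to $p$. It is nonempty by Lemma \ref{l:blow}. We show, by induction on $\#\mathcal B$, that the mass of $p$ is the total energy of $\mathcal B$.

Let $y_n$ be the centres of one member. Let $\tilde r_n=o(r_n)$ be the maximum over $\mathcal B$ of the scale plus the distance of the centre from $y_n$. In the frame $(y_n,\tilde r_n)$, the limit map is constant or belongs to $\mathcal B$, and the other members of $\mathcal B$ converge to atoms. By the choice of $\tilde r_n$, no atom receives all of $\mathcal B$. By induction, the total mass of the limit measure in this frame is the total energy of $\mathcal B$.

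Let $K_n\to\infty$ slowly, and set $r_n^-=K_n\tilde r_n$ and $r_n^+=r_n/K_n$. If \eqref{hyp} failed, a frame centred at $y_n$ with scale in $[r_n^-,r_n^+]$ would have a nonconstant limit or an atom away from the origin. Either would give a new bubble. So case (A) of Lemma \ref{l:neck} applies and completes the induction.

\emph{Step 2: points of $S$.} By \eqref{Ex}, the limit measure in the frame $(x,\sqrt{T-t_n})$ is a single atom of mass $\E_x$. Step 1 applies to it.

\emph{Step 3: collars.} Let the $a_n^i$ be $0$ together with the values of $a$ at the centres of the bubbles in the collar, and define $d$ as in (B). Consider the frames of scale $\ell_n/2$ centred on these circles, identifying those at distance $O(\ell_n)$ from each other. By Step 1, if $K_n\to\infty$ slowly enough, the energy of $u(t_n)$ on $\{d\le K_n\ell_n\}$ converges to the total energy of the bubbles in the collar. Put $r_n^-=K_n\ell_n$. By Lemma \ref{l:blow}(2), a failure of \eqref{hyp} would give a new bubble. So Lemma \ref{l:neck} shows that the energy on $\{K_n\ell_n\le d\le\sqrt{\ell_n}\}$ tends to zero.

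It remains to treat $\{d\ge\sqrt{\ell_n},\,|a|\le\ell_n\}$. Take good times $t_n'$ at scale $\sqrt{\ell_n}$, so that $\ell_nD(t_n')\to0$. For large $n$,
\[
\A(t_n')\cap\{|a|\le3\ell_n\}\subset\{d\le\tfrac14\sqrt{\ell_n}\},
\]
since otherwise \eqref{transfer} and Lemma \ref{l:blow}(2) would give a new bubble. At time $t_n'$, all points of $\{d\ge\frac12\sqrt{\ell_n},\,|a|\le2\ell_n\}$ are therefore far. By Lemmas \ref{l:hopf} and \ref{l:a}, the energy of this set is at most
\[
C\ell\I+C\ell^2(1+D)\le C\sqrt{\ell D}+C\ell\la(1+\sqrt D)+C\ell^2(1+D)\to0 .
\]
By \eqref{transfer}, the energy of $u(t_n)$ on $\{d\ge\sqrt{\ell_n},\,|a|\le\ell_n\}$ tends to zero too.

Thus the energy on $\{|a|\le\ell_n\}$ converges to the total energy of the bubbles in the collar. By Proposition \ref{p:where}, it also converges to $\E_j$. Treating the finitely many collars and points of $S$ in turn completes the proof.
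\end{proof}

\section{A flow that degenerates in finite time}\label{s:example}

It suffices to prove Theorem \ref{example} for $\gamma=2$. Indeed, a surface of genus $\gamma$ is an unbranched cover of one of genus $2$, and solutions of \eqref{flow} lift. The projection $P_g$ commutes with pull-back because the sum over sheets, which is the adjoint of pull-back, preserves holomorphic differentials.

\subsection{The target and the initial data}

For $z>0$ let
\[
f(z)=1+\int_z^\infty e^{-y^{1/9}}dy,\qquad\text{so that}\qquad-f'(\mu^9)=e^{-\mu}.
\]
Fix $z_0\ge10$ with $f(z_0)\le\frac32$.

Give $T^2=(\R/\mathbb Z)^2$ the metric $g_{T^2}=dy^2+(dx+q(x)\,dy)^2$, where $q$ is smooth and periodic, with $q(x)=x^2$ on $[0,\frac12]$. The field $\nabla y=\partial_y-q\,\partial_x$ has unit length, so its integral curves are unit speed geodesics. One of them is the spiral $\Gamma(z)=(1/z,z)$, $z>5$.

Take smooth cut-offs $\xi_1,\xi_2:\R\to[0,1]$, where $\xi_1=0$ on $(-\infty,4]$ and $\xi_1=1$ on $[5,\infty)$, while $\xi_2$ is supported in $(-\frac12,\frac12)$ and equals $1$ near $0$. Set $\F(0,y)=1$ and
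\[
\F(x,y)=1+\sum_{m\in\mathbb Z}\big(\xi_1\cdot(f-1)\big)(y+m)\;\xi_2\big(x^{-1}-y-m\big),\qquad0<x<1 .
\]
All derivatives of $f-1$ decay faster than any power, so $\F\geq1$ is smooth on $T^2$. Near $\Gamma(z)$ it equals $f(y)$, for the lift of $y$ close to $z$. Hence $\nabla\F(\Gamma(z))=f'(z)\Gamma'(z)$. Our target is
\[
N=T^2\times S^2,\qquad g_N=g_{T^2}+\F\,g_{S^2},
\]
where $S^2\subset\mathbb C\times\R$ is the unit sphere.

Let $(M,g(0))$ be the double of a hyperbolic one-holed torus whose boundary $\sigma$ is a very short geodesic. It has two commuting isometric involutions. One is the reflection $R_1$, whose fixed set is $\sigma$. The other, $R_2$, is the elliptic involution on each half, and it acts on $\sigma$ as a half-turn. They have no common fixed point.

Let $\phi_0(s,\theta)=(\sin\alpha(s)\,e^{i\theta},\cos\alpha(s))$ on the collar, extended by constants. Here $\alpha(-s)=\pi-\alpha(s)$, and $\alpha$ is a fixed cut-off of the profile $2\arctan e^{-s}$ of the conformal map. We choose it equal to $0$ for large $s$ and such that $E(\phi_0)\le5\pi$. The initial map is $(\Gamma(z_0),\phi_0)$, and its energy is less than $E_0:=8\pi$.

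Let $u=(v,\phi)$ and $g$ be the smooth solution on its maximal interval $[0,T)$. The first component satisfies $\pt v=\tau_g(v)-\frac12|d\phi|^2\nabla\F(v)$. Let $z$ solve
\begin{equation}\label{z}
\pt z=\Delta_gz-\tfrac12f'(z)|d\phi|^2,\qquad z(0)=z_0 .
\end{equation}
Then $z\ge z_0$ by the maximum principle, and $\Gamma(z)$ solves the equation for $v$. By uniqueness, $v=\Gamma(z)$.

The flow does not depend on the orientation of $M$, so uniqueness also preserves the symmetries. Thus $R_1$ and $R_2$ remain isometries. The map $\phi$ intertwines them with the reflection in the equator and the half-turn about the poles, respectively. In particular $\sigma$ remains a geodesic, and in the collar coordinates of $g(t)$,
\begin{equation}\label{odd}
\phi(0,\theta+\pi)=-\phi(0,\theta).
\end{equation}

\begin{lemma}\label{l:nopoint}
If $T<\infty$, then the solution degenerates at $T$.
\end{lemma}

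\begin{proof}
Otherwise energy concentrates on a nonempty finite set \cite{R}. This set is invariant under $R_1$ and $R_2$, so it has at least two points. At each of them a bubble $(v_\infty,\phi_\infty)$ forms along a common sequence of times on which the rescaled tension tends to zero \cite[Proposition 3.3]{RT4}.

We have $v^*dy=dz$, $|dv|=|dz|$ and $\Delta z\le\pt z$. In the limit, $v_\infty^*dy=dz_\infty$ for a smooth superharmonic function $z_\infty$ on $S^2$, and $|dv_\infty|=|dz_\infty|$. So $v_\infty$ is constant, and $\phi_\infty$ is a nonconstant harmonic map to the round sphere. Each bubble then has energy at least $4\pi$, which contradicts $E(0)<8\pi$.
\end{proof}

\subsection{The collar pinches}

We shall see that if $\ell$ stops decreasing, the bubble held in place by \eqref{odd} pushes $z$ up to about $\la^9$. On the other hand, $z$ can be that large only on a set of small area. The resulting gradient makes $\I$ large, and so forces $\ell$ down after all.

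The area bound is elementary. Since $dv_g$ is constant in time and $|f'|$ is decreasing, \eqref{z} and Kato's inequality give $\frac{d}{dt}\int(z-\mu^9)_+\,dv_g\le8\pi e^{-\mu}$. Hence
\begin{equation}\label{tail}
\int_M(z-\mu^9)_+\,dv_g\le8\pi e^{-\mu}\qquad\text{for }t\le1\text{ and }\mu^9\ge z_0 .
\end{equation}

\begin{lemma}\label{l:gain}
There is $\la_*$, independent of $g(0)$, with the following property. If $\la_0:=\la(t_0)\ge\la_*$ and $I=[t_0,t_0+\la_0^{-2}]\subset[0,1]\cap[0,T)$, then $\la$ takes the value $\la_0+1$ in $I$.
\end{lemma}

\begin{proof}
Suppose that $\la<\la_0+1$ on $I$. We have $\la_0\int_I(1+\sqrt D)\le C$. So \eqref{rate} shows that $\la\ge\la_0-C$ on $I$, and that $\int_I\I\le C$.

Let $\ell_0=\ell(t_0)$. Take a cut-off $\vph=\vph(a)$ equal to $1$ on $\{|a|\le\ell_0\}$ and supported in $\{|a|\le2\ell_0\}$, obtained by rescaling a fixed function. By \eqref{area} and Lemma \ref{l:a}, $|\Delta\vph|+|\pt\vph|\le C(1+\sqrt D)$ on $I$. By \eqref{tail} with $\mu=\la_0$, the integral of $z$ over the support of $\vph$ is at most $C\ell_0\la_0^9$. Testing \eqref{z} with $\vph$ therefore gives
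\[
\int_I\int\vph|f'(z)||d\phi|^2dv_g\,dt\le C\ell_0\la_0^9 .
\]
Since $|I|=\la_0^{-2}$, there is a time in $I$ at which
\begin{equation}\label{goodt}
\int\vph|f'(z)||d\phi|^2dv_g\le C\ell\la^{11},\qquad\I+D\le C\la^2 .
\end{equation}
We work at this time, and write $\bar z(s)$ for the mean of $z$ over $\{s\}\times S^1$.

The energy bound gives $\|\phi(s,\cdot)-\phi(0,\cdot)\|_{L^2}\le C\sqrt{|s|}$. With \eqref{odd}, this implies that $\int|\phi_\theta|^2d\theta\ge c$ for all $s\in[0,c]$. By \eqref{goodt} we can choose $s_1\in[0,c]$ for which also
\[
\int|z_\theta|^2d\theta\le C,\qquad\int|f'(z)||\phi_\theta|^2d\theta\le C\ell\la^{11}.
\]
Somewhere on this circle $|f'(z)|\le\ell\la^{12}$, and the oscillation of $z$ on it is at most $C$. So
\[
\bar z(s_1)\ge(\la-12\log\la)^9-C .
\]

Let $J\ni s_1$ be the $s$-interval on which $0\le a\le\ell\la^{13}$. The cylinder $J\times S^1$ has area $2\pi\ell\la^{13}$. By \eqref{tail} with $\mu=\la-13\log\la$, there is $s_2\in J$ with
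\[
\bar z(s_2)\le(\la-13\log\la)^9+4 .
\]
For large $\la_*$ it follows that $\bar z(s_1)-\bar z(s_2)\ge\la^8\log\la$.

On the other hand, $|z_s|\le|u_s|$, so $|\bar z'|\le C(\sqrt{|\psi|}+\sqrt\vth)$. Since $\int_J\rho^2ds=\ell\la^{13}$, Cauchy--Schwarz and \eqref{goodt} give
\[
\int_J\sqrt{|\psi|}\,ds\le(\I\la^{13})^{1/2}\le C\la^{15/2}.
\]
Treating the far points by \eqref{basic} and the others by the energy bound, we also get
\[
\int_J\sqrt\vth\,ds\le C(1+\sqrt D)+C\sqrt\la\le C\la .
\]
Thus $\la^8\log\la\le C\la^{15/2}$, which is false when $\la_*$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Choose $g(0)$ with $\la(0)\ge\max(\la_*,3)$. Then $\sum_{m\ge0}(\la(0)+m)^{-2}<1$. If $T>1$, repeated use of Lemma \ref{l:gain} shows that $\la$ is unbounded on $[0,1]$, which is impossible for a smooth solution. So $T\le1$, and by Lemma \ref{l:nopoint} the solution degenerates at $T$.
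\end{proof}

\begin{thebibliography}{99}\small
\bibitem{DT} W. Ding and G. Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces.} Comm. Anal. Geom. 3 (1995).
\bibitem{HRT} T. Huxol, M. Rupflin and P. M. Topping, \emph{Refined asymptotics of the Teichm\"uller harmonic map flow into general targets.} Calc. Var. PDE 55 (2016).
\bibitem{JLS} J. Jendrej, A. Lawrie and W. Schlag, \emph{Continuous in time bubble decomposition for the harmonic map heat flow.} arXiv:2304.05927.
\bibitem{KRT} J. Kohout, M. Rupflin and P. M. Topping, \emph{Uniqueness and nonuniqueness of limits of Teichm\"uller harmonic map flow.} arXiv:1909.06422.
\bibitem{RR} C. Robertson and M. Rupflin, \emph{Finite-time degeneration for variants of Teichm\"uller harmonic map flow.} J. London Math. Soc. (2) 102 (2020), 535--556.
\bibitem{R} M. Rupflin, \emph{Flowing maps to minimal surfaces: existence and uniqueness of solutions.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).
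\bibitem{RT1} M. Rupflin and P. M. Topping, \emph{Flowing maps to minimal surfaces.} Amer. J. Math. 138 (2016).
\bibitem{RT2} M. Rupflin and P. M. Topping, \emph{Teichm\"uller harmonic map flow into nonpositively curved targets.} J. Differential Geom. 108 (2018).
\bibitem{RT3} M. Rupflin and P. M. Topping, \emph{Horizontal curves of hyperbolic metrics.} Calc. Var. PDE 57 (2018).
\bibitem{RT4} M. Rupflin and P. M. Topping, \emph{Global weak solutions of the Teichm\"uller harmonic map flow into general targets.} Anal. PDE 12 (2019), 815--842; arXiv:1709.01881.
\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward, \emph{Topping's conjecture for solutions of harmonic map flow with isolated bubbles.} arXiv:2610.13746.
\bibitem{SW} C. Song and A. Waldron, \emph{Harmonic map flow for almost-holomorphic maps.} arXiv:2009.07242.
\bibitem{S} M. Struwe, \emph{On the evolution of harmonic maps in higher dimensions.} J. Differential Geom. 28 (1988).
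\bibitem{T} P. M. Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow.} Math. Z. 247 (2004).
\end{thebibliography}
\end{document}
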